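\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\w{\wedge}
\newcommand\dd{{\mathrm d}}
\newcommand\ii{{\mathrm i}}
\newcommand\bi{\mathbf{i}}
\newcommand\BR{\mathbb{R}}
\newcommand\BH{\mathbb{H}}
\newcommand\CU{\mathcal{U}}
\newcommand\vt{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Area minimizers and the Lawson--Osserman cone]{Area-minimizing currents asymptotic to the Lawson--Osserman cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the area-minimizing integral cycles in $\BR^7$ whose tangent cone at infinity is the Lawson--Osserman cone. Up to translation and dilation there are exactly three: the cone, the coassociative smoothing of Harvey and Lawson, and the entire minimal graph of Ding and Yuan. In particular, the Ding--Yuan graph minimizes area, although no parallel form calibrates it. We also solve the Plateau problem for the graph of every positive multiple of the Hopf map. The proof rests on a non-parallel calibration whose calibrated planes form a foliation.
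\end{abstract}

\maketitle

\section{Introduction}

An area-minimizing cone describes a singularity, and the complete minimizers asymptotic to it describe how that singularity can be resolved. In codimension one these resolutions are well understood for the basic cones. Hardt and Simon \cite{HS} showed that each side of a minimizing hypercone with an isolated singularity is foliated by the dilates of a smooth minimizer. For the minimizing quadratic cones, Simon and Solomon \cite{SS} proved that the translates of these leaves and of the cone are the only minimal hypersurfaces asymptotic to the cone; see also \cite{Ma}. Both theorems depend on the maximum principle for hypersurfaces.

The corresponding uniqueness and regularity question in higher codimension is stated by Lee in \cite{Lee}. For two transverse planes on the borderline of the angle criterion, it was answered through the work of Imagi--Joyce--Oliveira dos Santos \cite{IJS}, Lee \cite{Lee} and Li--Wang \cite{LW}. Two-dimensional minimizers of density two were classified by Edelen--Franco Reyna--Minter \cite{EFM}. In these results the cone is a union of planes, and the currents turn out to be calibrated by a parallel form.

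In this article we consider the cone of Lawson and Osserman \cite{LO}, the classical example of a singular Lipschitz solution of the minimal surface system. Write $\BR^7=\BH\oplus\im\BH$. A curve $\gamma$ in the quadrant $\{r,s\geq0\}$ generates the set
\begin{align}\label{orbit}
\{(rg,\ s\,g\bi\bar g)\ :\ (r,s)\in\gamma,\ g\in S^3\}~.
\end{align}
Three minimal varieties of this form are relevant here.
\begin{enumerate}
\item The \emph{Lawson--Osserman cone} $C$ is generated by the ray $2s=\sqrt5\,r$. Harvey and Lawson \cite[IV.3]{HL} proved that it is coassociative.
\item The \emph{Harvey--Lawson smoothing} $M_+$ is generated by the branch of $s(4s^2-5r^2)^2=1$ above that ray. It is a smooth coassociative submanifold, diffeomorphic to a plane bundle over $S^2$.
\item The \emph{Ding--Yuan graph} $M_-$ \cite{DY} is generated by a curve below the ray which leaves the origin tangent to the $r$-axis. It is a smooth entire minimal graph over $\BH$. We recall its construction in section \ref{sc_geom}.
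\end{enumerate}
Lotay \cite{Lo} determined the low-order coassociative deformations of $C$. Ding and Zhang \cite{DZ} recently proved that $C$ is integrable, and studied the convergence of minimal submanifolds to it. Xu, Yang and Zhang \cite{XYZ1,XYZ2} constructed many analogues of $C$ and $M_-$, and decided for a number of these cones whether they minimize. As far as we are aware, it was not known whether $M_-$ is area-minimizing, or which minimizers are asymptotic to $C$.

Our first theorem solves the Plateau problem for the boundary data of Lawson and Osserman,
\[
\Gamma_\kappa=\{(g,\ \kappa\,g\bi\bar g):g\in S^3\}~,\qquad \kappa>0~.
\]

\begin{thm}\label{plateau}
The Ding--Yuan graph is area-minimizing. For every $\kappa>0$, the sphere $\Gamma_\kappa$ bounds exactly one area-minimizing integral current. This current is a piece of a dilate of $M_-$ if $\kappa<\sqrt5/2$, of $C$ if $\kappa=\sqrt5/2$, and of a dilate of $M_+$ if $\kappa>\sqrt5/2$.
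\end{thm}

Thus the minimizer is singular for a single value of $\kappa$, at which its topology changes. The main result says that there are no other resolutions of the cone.

\begin{thm}\label{main}
Let $T$ be an area-minimizing locally integral $4$-cycle in $\BR^7$. Suppose that $C$, with multiplicity one, is a tangent cone of $T$ at infinity. Then, after a translation and a dilation, $T$ is $C$, $M_+$ or $M_-$.
\end{thm}

No symmetry, smoothness or rate of convergence is assumed. In particular, $T$ is smooth unless it is a translate of the cone.

\begin{rmk}
We do not settle the same question for cycles that are merely stationary. The minimizing property is used in the comparison argument of section \ref{sc_main}.
\end{rmk}

The dilates and suitable rotations of $C$ and $M_\pm$ foliate the complement of two linear subspaces of $\BR^7$. This is explained in section \ref{sc_geom}. A minimal foliation of codimension one is automatically calibrated, a fact that underlies \cite{BDG}. In codimension three it is not, and the main work is to construct a calibration. We do so in section \ref{sc_cal}, using elementary estimates that are proved in the appendix. Theorem \ref{plateau} is deduced in section \ref{sc_plateau}.

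Section \ref{sc_main} contains the proof of Theorem \ref{main}. As in \cite{Lee}, we show that the difference between mass and the integral of a calibration vanishes; this difference is the calibration energy of \cite{MR}. The coassociative form cannot serve this purpose, since it does not calibrate $M_-$.

\subsection{Notations and conventions}
A point of $\CU=\{rs>0\}\subset\BR^7$ is written as $(rg,sp)$ with $g\in S^3$ and $p\in S^2$. Let $(\rho,\vt)$ be polar coordinates in the $(r,s)$-plane, and set
\[
u=\frac{s^2}{r^2}=\tan^2\vt~,\qquad \tan\alpha=\frac{2s}{r}~,\qquad w=\cos^2\alpha=\frac1{1+4u}~.
\]
The cone lies in the hypersurface $u=5/4$, where $w=1/6$. We call $\{0<u<5/4\}$ the \emph{lower sector} and $\{0<w<1/6\}$ the \emph{upper sector}. Vectors and $1$-forms are identified by the Euclidean metric. Decimal numbers denote exact rational numbers.

\section{Geometry of the Lawson--Osserman cone}\label{sc_geom}

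\subsection{The profile curves}
The orbit in \eqref{orbit} over $(r,s)$ has volume proportional to $V=r(r^2+4s^2)$. Consider the orthonormal frame
\[
t=\cos\beta\,\dd r+\sin\beta\,\dd s~,\qquad n=-\sin\beta\,\dd r+\cos\beta\,\dd s~,\qquad \beta=\vt+\chi(\vt)~.
\]
The form $Vt$ is closed if and only if $\partial_t\beta=\partial_n\log V$, that is,
\begin{align}\label{ode}
\left(\frac{\dd\chi}{\dd\vt}+4\right)\sin\chi=\frac{\sqrt u\,(5-4u)}{1+4u}\cos\chi~.
\end{align}

In the upper sector we take $\beta=\pi-2\alpha$. Then
\begin{align}\label{upper}
Vt=\dd\big(2r^2s^2-\tfrac14r^4\big)~,
\end{align}
and $s(4s^2-5r^2)^2$ is constant along $t$. The integral curves generate the dilates of $M_+$.

In the lower sector we write
\begin{align}\label{defj}
\tan\chi=\sqrt u\,j~,\qquad j=\frac{5-4u}{(1+4u)E}~,
\end{align}
with a positive function $E(u)$. Then \eqref{ode} says that $\dd\chi/\dd\vt=E-4$. This is equivalent to $\mathcal D[E]=0$, where
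\begin{align*}
\mathcal D[E]={}&(1+u)(5-32u-16u^2)E+(4-E)\big((1+4u)^2E^2+u(5-4u)^2\big)\\
&-2u(1+u)(5-4u)(1+4u)\frac{\dd E}{\dd u}~.
\end{align*}

\begin{lem}\label{lem_E}
There is a smooth solution of $\mathcal D[E]=0$ on $(0,5/4)$ such that
\[
E\leq\frac{5+12u}{1+4u}~,\qquad E\geq\frac{5+10.5u}{1+4u}\ \text{ for }u\leq\tfrac12~,\qquad E\geq4-1.2u\ \text{ for }u\geq\tfrac12~.
\]
\end{lem}

\begin{proof}
Call the three bounds $E_0,E_1,E_2$. Substitution gives
\begin{align*}
(1+4u)\mathcal D[E_0]&=-u(40+72u+320u^2+128u^3)~,\\
(1+4u)\mathcal D[E_1]&=u(20+140.25u-289.625u^2-80u^3)~,\\
\mathcal D[E_2]&=(5-4u)(4-13.36u+1.888u^2+33.984u^3-6.912u^4)~.
\end{align*}
The first expression is negative. The cubic in the second is concave and is positive at $0$ and $1/2$. On $[1/2,5/4]$, the quartic in the third exceeds $4-13.36u+25u^3$, which is increasing and positive there. Moreover, $E_1(1/2)>E_2(1/2)$. Hence a solution that starts between the bounds at some $u_0>0$ stays between them on $[u_0,5/4)$. Let $u_0\to0$ and pass to a convergent subsequence.
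\end{proof}

Fix this solution. Since $5/2\leq E\leq5$, the function $\chi$ is Lipschitz and tends to $0$ as $u\to5/4$. So $t$ is locally Lipschitz on the open quadrant, is smooth in each sector, and is radial on the ray between them.

Along an integral curve in the lower sector, $\dd\log\rho/\dd\vt=\cot\chi$. Hence $\rho\to\infty$ as $u\to5/4$. As $u\to0$ we have $\cot\chi=1/\vt+O(\vt)$, so the curve tends to the origin with $s/r^2$ converging and $\beta\to0$. Since $uj<1$, we also have $\cos\beta>0$. The curve therefore generates an entire $C^1$ minimal graph, which is analytic by \cite{Mo}. The solution of \eqref{ode} with $0<\chi<\pi/2$ and $\chi(0+)=0$ is unique, because $\cot\chi$ is decreasing. Thus these graphs are the dilates of the Ding--Yuan graph $M_-$.

\subsection{Invariant forms and the foliation}
Let $\dd g\,\bar g=\sigma_1\bi+\sigma_2\mathbf j+\sigma_3\mathbf k$, so that $\dd\sigma_1=2\sigma_2\w\sigma_3$ and cyclically. Summing over repeated indices, define on $S^3\times S^2$
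\begin{gather*}
\theta=p_a\sigma_a~,\qquad \omega_1=\tfrac12\epsilon_{abc}\,p_a\,\sigma_b\w\sigma_c~,\qquad \omega_2=\tfrac12\epsilon_{abc}\,p_a\,\dd p_b\w\dd p_c~,\\
\omega_3=\sigma_a\w\dd p_a~,\qquad \omega_4=-\epsilon_{abc}\,p_a\,\sigma_b\w\dd p_c~.
\end{gather*}
Here $\theta\w\omega_1$ and $\omega_2$ are the volume forms of $S^3$ and $S^2$. All five forms are invariant under the action $(g,p)\mapsto(hg,hp\bar h)$ of $\mathrm{SU}(2)$, so identities between them can be checked at $p=\bi$. One finds
\begin{align}\label{structure}
\dd\theta=2\omega_1-\omega_3~,\qquad \dd(\theta\w\omega_2)=2\omega_1\w\omega_2~,\qquad \dd\omega_4=2\theta\w(\omega_3-\omega_2)~.
\end{align}

Put $e_0=r\theta$. At $p=\bi$, define complex $1$-forms by
\[
\begin{pmatrix}\zeta_1\\ \zeta_2\end{pmatrix}
=\begin{pmatrix}\cos\alpha&\sin\alpha\\-\sin\alpha&\cos\alpha\end{pmatrix}
\begin{pmatrix}r(\sigma_2+\ii\sigma_3)\\ \ii s(\dd p_2+\ii\,\dd p_3)\end{pmatrix}~,\qquad \Omega_a=\frac\ii2\zeta_a\w\bar\zeta_a~.
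\]
Together with $t,n,e_0$, their real and imaginary parts form an orthonormal coframe. We have
\begin{align}\label{rotate}\begin{split}
r^2\omega_1+s^2\omega_2&=\Omega_1+\Omega_2~,\qquad s^2(4\omega_1+\omega_2-2\omega_3)=(1+4u)\Omega_2~,\\
rs(\omega_2-\omega_3)&=\frac rs\,\Omega_2+\im(\bar\zeta_1\w\zeta_2)~,\qquad rs\,\omega_4=\re(\bar\zeta_1\w\zeta_2)~.
\end{split}\end{align}

Let $\tau$ be the unit $4$-vector field on $\CU$ dual to $t\w e_0\w\Omega_1$. It is locally Lipschitz and invariant under dilations. Its planes are given by $n=\zeta_2=0$, and $\zeta_2=0$ means that $\bar gpg$ is constant. Hence $\tau$ is tangent to a foliation of $\CU$. The closures of the leaves with $\bar gpg=\bi$ are $C$ and the dilates of $M_\pm$. We orient them by $\tau$.

\section{The calibration}\label{sc_cal}

\subsection{A family of closed forms}
Given two functions $k$ and $x$ of $u$, let
\[
B=\tfrac12k\,r^2s^2~,\qquad \gamma=rs^2\,t-\dd B-\tfrac12r^2s\,x\,n~,
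\]
and define
\begin{align}\label{psi}
\psi=Vt\w\theta\w\omega_1+\dd\big(B\,\theta\w(\omega_2-4\omega_1)+\gamma\w\omega_4\big)~.
\end{align}
This form is closed. Expanding it with \eqref{structure} and \eqref{rotate} gives
\begin{align}\label{normal}\begin{split}
\psi={}&t\w e_0\w(\Omega_1+\mu\,\Omega_2)+n\w e_0\w\big(y\,\Omega_2-x\im(\bar\zeta_1\w\zeta_2)\big)\\
&+k\,\Omega_1\w\Omega_2-m\,t\w n\w\re(\bar\zeta_1\w\zeta_2)~,
\end{split}\end{align}
where
\begin{align}
\mu\,t+\Big(y+\frac rsx\Big)n&=t-(1+4u)\Big(\frac{\dd B}{rs^2}-t\Big)~,\label{muy}\\
m&=2w\Big(\cos\beta+\frac sr\sin\beta\Big)+\frac{\dv(r^2s\,x\,t)}{2rs}~.\label{m}
\end{align}
The divergence is taken in the $(r,s)$-plane. Formula \eqref{m} expresses $\dd\gamma=-m\,rs\,t\w n$, and follows from $rs^2t=\frac14(1-w)Vt$ and $\dd(Vt)=0$.

By \eqref{normal}, $\psi(\tau)=1$ for every choice of $k$ and $x$. We must choose them so that $\psi$ has comass one.

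\subsection{An estimate from linear algebra}
The next proof makes a quadratic form nonnegative by adding Pl\"ucker relations to it, a device familiar from Thorpe's work on curvature operators \cite{Th}.

\begin{lem}\label{lem_comass}
Let $\psi$ be a $4$-covector of the form \eqref{normal} with $|k|<1$, and put $\lambda=(1-\mu)/2$. Suppose that there is a number $e$ with $ex=0$ and $x^2+m^2+e^2<1$ such that
\begin{gather}
\max(x^2,m^2)<\lambda<1~,\label{c1}\\
(e-k\mu)^2<(1-k^2)\Big(1-\mu^2-\frac{\lambda y^2}{\lambda-x^2}\Big)~,\label{c2}\\
\frac{x^2+m^2-2kxm}{1-k^2}+\frac{(1-m^2)\,y^2}{1-x^2-m^2-e^2}<1~.\label{c3}
\end{gather}
Then $\psi(\xi)<1$ for every unit simple $4$-vector $\xi\neq\tau$.
\end{lem}

\begin{proof}
Orient $\BR^7$ by $t\w n\w e_0\w\Omega_1\w\Omega_2$. Then $*\psi=-n\w\Xi+\Theta$ with
\[
\Xi=\Omega_2+\mu\,\Omega_1+k\,t\w e_0~,\qquad \Theta=y\,t\w\Omega_1+\re\big((me_0-\ii xt)\w\bar\zeta_1\w\zeta_2\big)~.
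\]
A unit simple $3$-vector can be written as $v\w\eta$, where $\eta$ is a unit simple $2$-vector in $n^\perp$ and $v$ is a unit vector orthogonal to $\eta$. By the Cauchy--Schwarz inequality,
\[
(*\psi)(v\w\eta)^2\leq\Xi(\eta)^2+|\Theta(\eta,\cdot)|^2~.
\]
Introduce the following coordinates of $\eta$, for $a=1,2$:
\begin{gather*}
A_0=(t\w e_0)(\eta)~,\quad A_a=\Omega_a(\eta)~,\quad P=(\bar\zeta_1\w\zeta_2)(\eta)~,\quad N=(\zeta_1\w\zeta_2)(\eta)~,\\
Z_a=(t\w\zeta_a)(\eta)~,\quad \ii W_1=(e_0\w\zeta_1)(\eta)~,\quad -\ii W_2=(e_0\w\zeta_2)(\eta)~.
\end{gather*}
Then
\begin{align*}
1&=A_0^2+A_1^2+A_2^2+\tfrac12(|P|^2+|N|^2)+\textstyle\sum_a(|Z_a|^2+|W_a|^2)~,\\
|\Theta(\eta,\cdot)|^2&=(yA_1+x\im P)^2+m^2(\re P)^2+|xZ_1+mW_1|^2+|yZ_1+xZ_2+mW_2|^2~.
\end{align*}
Since $\eta$ is simple,
\[
A_0A_1=\re\bar Z_1W_1~,\qquad A_0A_2=-\re\bar Z_2W_2~,\qquad 4A_1A_2=|P|^2-|N|^2~.
\]
These relations give
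\begin{align}\label{sos}
1-\Xi(\eta)^2-|\Theta(\eta,\cdot)|^2=Q_0+Q_1+Q_2-|yZ_1+xZ_2+mW_2|^2~,
\end{align}
where
\begin{align*}
Q_0={}&(1-k^2)A_0^2+2(e-k\mu)A_0A_1+(1-\mu^2)A_1^2+\lambda|P|^2+(1-\lambda)|N|^2\\
&-(yA_1+x\im P)^2-m^2(\re P)^2~,\\
Q_1={}&|Z_1|^2+|W_1|^2-2e\re\bar Z_1W_1-|xZ_1+mW_1|^2~,\\
Q_2={}&|Z_2|^2+|W_2|^2+2k\re\bar Z_2W_2~.
\end{align*}

Minimizing over $\im P$, we see from \eqref{c1} and \eqref{c2} that $Q_0$ is positive definite in $(A_0,A_1,P,N)$. The forms $Q_1$ and $Q_2$ are positive definite as well, and
\[
|Z_1|^2\leq\frac{1-m^2}{1-x^2-m^2-e^2}\,Q_1~,\qquad |xZ_2+mW_2|^2\leq\frac{x^2+m^2-2kxm}{1-k^2}\,Q_2~.
\]
By Cauchy--Schwarz again, $|yZ_1+xZ_2+mW_2|^2$ is at most $Q_1+Q_2$ times the left side of \eqref{c3}.

Hence \eqref{sos} is nonnegative, and it vanishes only if all coordinates other than $A_2$ vanish. In that case $\eta$ is the $\zeta_2$-plane and $\Theta(\eta,\cdot)=0$, so $(*\psi)(v\w\eta)=1$ forces $v=\pm n$. The orthogonal complement of this $3$-plane is $\tau$.
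\end{proof}

\subsection{The choice of coefficient functions}
We take
\begin{align}
k&=0.675+0.12u~,& x&=-0.675+0.26u~,& e&=0&&\text{in the lower sector},\label{choice1}\\
k&=1-w-\frac{w\min(w,\frac1{12})}{2(1-w)}~,& x&=0~,& e&=1-6w&&\text{in the upper sector}.\label{choice2}
\end{align}
Both formulas give $k=33/40$ at $u=5/4$. The following lemma is proved in the appendix.

\begin{lem}\label{lem_check}
With these choices, the hypotheses of Lemma \ref{lem_comass} hold almost everywhere. On each compact subset of $\CU$ the coefficients are bounded, and the strict inequalities hold with a uniform margin.
\end{lem}

\begin{prop}\label{prop_cal}
The form $\psi$ has comass one almost everywhere, and is closed on $\BR^7$ in the sense of distributions.
\end{prop}

\begin{proof}
The first assertion follows from the two lemmas. The function $B$ and the closed form $Vt$ are locally Lipschitz on $\CU$. The function $x$ jumps across $u=5/4$. But $n$ is the conormal of that hypersurface, so $\dd(r^2s\,x\,n)$ has no singular part. Therefore \eqref{psi} holds on $\CU$ in the sense of distributions, and $\dd\psi=0$ there. The complement of $\CU$ consists of two linear subspaces of codimension at least three. Since $\psi$ is bounded, a cutoff argument shows that $\dd\psi=0$ on $\BR^7$.
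\end{proof}

\section{The uniqueness of the leaves}\label{sc_plateau}

Let $\psi_\delta$ be the standard mollification of $\psi$. It is a smooth closed form of comass at most one. For $z\in\CU$ and a unit simple $4$-vector $\xi$, put
\[
D(z,\xi)=\liminf_{\delta\to0}\big(1-\psi_\delta(z)(\xi)\big)~.
\]
By the continuity of $\tau$ and the uniformity in Lemma \ref{lem_check}, $D(z,\xi)>0$ whenever $\xi\neq\tau(z)$.

As a function on the Grassmannian, $\psi$ has its maximum at $\tau$ and has uniformly bounded second derivatives. So there is a constant $K$ with $1-\psi(\xi)\leq K|\xi-\tau|^2$ almost everywhere. Consequently,
\begin{align}\label{quad}
\limsup_{\delta\to0}\big(1-\psi_\delta(z)(\xi)\big)\leq K|\xi-\tau(z)|^2\qquad\text{for every }z\in\CU~.
\end{align}

\begin{lem}\label{lem_compare}
Let $S$ and $S'$ be compactly supported integral $4$-currents with $\partial S=\partial S'$ and $\mathbf M(S)\leq\mathbf M(S')$. If $\|S'\|(\BR^7\setminus\CU)=0$, then
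\[
\int_\CU D(z,\vec S)\,\dd\|S\|\leq K\int|\vec S'-\tau|^2\,\dd\|S'\|~.
\]
\end{lem}

\begin{proof}
Since $S(\psi_\delta)=S'(\psi_\delta)$, we have
\[
\int\big(1-\psi_\delta(\vec S)\big)\,\dd\|S\|\leq\int\big(1-\psi_\delta(\vec S')\big)\,\dd\|S'\|~.
\]
Both integrands lie in $[0,2]$. Let $\delta\to0$, and apply Fatou's lemma and \eqref{quad}.
\end{proof}

\begin{lem}\label{lem_vanish}
Let $S$ be a compactly supported integral $4$-cycle with $\vec S=\pm\tau$ at $\|S\|$-almost every point of $\CU$. Then $S=0$.
\end{lem}

\begin{proof}
Suppose that a smooth vector field $v$ satisfies $v\w\vec S=0$ almost everywhere. Then $S(\mathcal L_v\omega)=S(\dd\iota_v\omega)+S(\iota_v\dd\omega)=0$ for every form $\omega$, so the flow of $v$ preserves $S$.

Apply this to $t$, multiplied by cutoff functions supported in one of the sectors. The integral curves of $t$ are unbounded, so the support of $S$ meets neither sector. The set $\{r=0\}$ has dimension three and carries no mass. On $\{s=0\}$ and on $\{u=5/4\}$, almost every tangent plane of $S$ contains the position vector. Hence $S$ is invariant under dilations. Having compact support, it vanishes.
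\end{proof}

\begin{proof}[Proof of Theorem \ref{plateau}]
The integral curve of $t$ through $(1,\kappa)$ generates $C$ or a dilate of $M_\pm$, according to the position of $\kappa$ relative to $\sqrt5/2$. Let $S'$ be its compact part bounded by $\Gamma_\kappa$. Suppose that $\partial S=\partial S'$ and $\mathbf M(S)\leq\mathbf M(S')$. By Lemma \ref{lem_compare}, $\vec S=\tau$ almost everywhere in $\CU$. By Lemma \ref{lem_vanish}, $S=S'$. Dilates of the pieces with $\kappa<\sqrt5/2$ exhaust $M_-$, so $M_-$ is area-minimizing.
\end{proof}

\begin{rmk}
No parallel form calibrates $M_-$. Indeed, such a form could be averaged over $\mathrm{SU}(2)$, and it would calibrate every dilate of $M_-$. The invariant parallel $4$-forms make up a two-dimensional space. On $\{p=g\bi\bar g\}$ they restrict to $\dd\Phi\w\theta\w\omega_1$ with $\Phi=ar^4+br^2s^2$. So we would have $\dd\Phi=Vt$ in the lower sector. The equation $|\dd\Phi|=V$ forces $\Phi=\pm(2r^2s^2-r^4/4)$. Neither sign is compatible with $0<\beta<\pi/2$ for small $u$.
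\end{rmk}

\section{The classification of entire minimizers}\label{sc_main}

\subsection{Jacobi fields and the expansion at infinity}
We need the homogeneous Jacobi fields of low degree on $C$. These have been studied in \cite{Lo} and \cite{DZ}. We recall how the following count is obtained.

\begin{lem}\label{lem_jacobi}
The degrees in $(-2,1]$ of homogeneous Jacobi fields on $C$ are $1$, $0$, $-\frac12$ and $-\frac32$. The fields of degree $1$ and $0$ are induced by rotations and translations, respectively. The others are multiples of $\rho^{-1/2}n$ and $\rho^{-3/2}n$.
\end{lem}

\begin{proof}
By McLean \cite{Mc}, normal fields on a coassociative submanifold correspond to self-dual $2$-forms $\omega$, and the second variation is a constant multiple of $\int|\dd\omega|^2$. On $C$, write $\omega=\dd\log\rho\w a+*a$, where $a$ is a $\rho$-dependent $1$-form on the link $L$. The integral becomes
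\[
\int\!\!\int_L\big(|\rho\,\partial_\rho a-*\dd a|^2+|\dd^*a|^2\big)\,\rho^{-3}\dd\rho~,
\]
and $|\omega|$ is a constant multiple of $\rho^{-2}|a|$. Since $b_1(L)=0$, there are two kinds of modes. A coexact form with $*\dd a=\nu a$ gives Jacobi fields of degrees $\nu-2$ and $-\nu$. An exact eigenform with Laplace eigenvalue $\Lambda$ gives the degrees $d$ with $d(d+2)=\Lambda$.

The link is the Berger sphere obtained from the unit $S^3$ by multiplying the metric by $4/9$ along the Hopf fibers and by $8/3$ in the horizontal directions. Its spectra are known; see \cite[\S5]{Lo}. For $l\geq0$ and $q\in\{-l,-l+2,\dots,l\}$, put $\Lambda_{l,q}=l(l+2)+5q^2$. The Laplace eigenvalues on functions are $\frac38\Lambda_{l,q}$, each with multiplicity $l+1$. For one orientation, the eigenvalues of $*\dd$ on coexact forms are
\[
\tfrac14\big(1+\sqrt{1+6\Lambda_{l,q}}\big)~,\qquad \tfrac14\big(1-\sqrt{1+6\Lambda_{l,q}}\big)\ \ (|q|<l)~,\qquad \tfrac32(l+2)~,
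\]
with multiplicities $l+1$, $l+1$ and $2(l+1)$. This is the relevant orientation, because translations give the eigenvalue $2$, while $-2$ is not on the list.

The eigenvalues of $*\dd$ in $[-1,3]$ are thus $\frac12,2,3$, with multiplicities $1,7,10$. The first positive Laplace eigenvalue is $3$, with multiplicity $7$. This gives the stated degrees.

The seven fields of degree $0$ are the translations. The stabilizer of $C$ in $\mathrm{SO}(7)$ acts effectively on $L$ by isometries, so it has dimension at most four. Hence rotations account for all $17$ fields of degree $1$. The degrees $-\frac12$ and $-\frac32$ share a one-dimensional space of sections over $L$. It is spanned by $n$, since $M_+$ is a normal graph over $C$ whose leading term is a nonzero multiple of $\rho^{-3/2}n$.
\end{proof}

Below, $X=O(\rho^d)$ means that $|\nabla^iX|\leq K_i\,\rho^{d-i}$ for all $i\geq0$.

\begin{lem}\label{lem_end}
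Let $T$ be as in Theorem \ref{main}. After a translation, $T$ coincides outside a compact set with the graph of a normal field $X$ over the end of $C$, and
\[
X=a\,\rho^{-1/2}n+O(\rho^{-5/4})\qquad\text{for some }a\in\BR~.
\]
\end{lem}

\begin{proof}
We use two standard facts from the work of Allard--Almgren \cite{AA} and Simon \cite{Si}; compare \cite[\S7]{DZ}.

First, suppose that a stationary integral varifold has a multiplicity one tangent cone at infinity, that the link is smooth, and that all Jacobi fields of the link are integrable. Then near infinity the varifold is the graph of a normal field $X=O(\rho^d)$ with $d<1$. By Lemma \ref{lem_jacobi}, this applies to $T$.

Second, if $X=O(\rho^d)$ with $d<1$, the minimal surface system shows that the Jacobi operator of $C$ maps $X$ to $O(\rho^{2d-3})$. Suppose that $d'>2d-1$ is not the degree of a Jacobi field. By separation of variables, $X$ is then a sum of homogeneous Jacobi fields with degrees in $(d',d]$ and a term $O(\rho^{d'})$.

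Finitely many applications of the second fact give $X=b^\perp+O(\rho^{-1/4})$ for some $b\in\BR^7$. After translating $T$ by $-b$, we have $X=O(\rho^{-1/4})$. One more application, with $d'=-5/4$, proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that the tangent cone is oriented by $\tau$, and that $T$ has been translated as in Lemma \ref{lem_end}. For large $R$, let $T_R$ be the compact part of $T$ bounded by the graph of $X$ over $C\cap\{\rho=R\}$.

We construct a competitor that is nearly tangent to the foliation. The graph of $aR^{-1/2}n$ over $C\cap\{\rho=R\}$ is a single orbit in \eqref{orbit}. It therefore bounds a compact piece $S_R$ of $C$ or of a dilate of $M_\pm$. Recall that $t$ is Lipschitz and dilation invariant, and that the ray $u=5/4$ is one of its integral curves. It follows that a collar of $\partial S_R$ is the graph of a field $f_R(\rho)\,n$ over $C\cap\{R/2\leq\rho\leq R\}$, where $R^{-1}f_R$, $f_R'$ and $Rf_R''$ tend to zero uniformly as $R\to\infty$.

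Fix a smooth function $\phi$ that vanishes near $1/2$ and has $\phi(1)=1$. Replace the collar by the graph of
\[
f_R(\rho)\,n+\phi(\rho/R)\,\big(X-a\rho^{-1/2}n\big)~.
\]
The resulting current $S_R'$ has the same boundary as $T_R$. The modification moves points by at most a constant times $R^{-5/4}$, and tangent planes by at most a constant times $R^{-9/4}$. Near the collar, the Lipschitz constant of $\tau$ is of order $1/R$. Thus $|\vec S_R'-\tau|\leq K'R^{-9/4}$ on the modified collar, whose volume is of order $R^4$. Elsewhere $\vec S'_R=\tau$. Since $T$ is minimizing, Lemma \ref{lem_compare} gives
\[
\int_\CU D(z,\vec T)\,\dd\|T_R\|\leq K''R^{-1/2}~.
\]
Letting $R\to\infty$, we conclude that $\vec T=\tau$ almost everywhere in $\CU$.

The end of $T$ is now a connected submanifold of $\CU$ tangent to $\tau$. So $\bar gpg$ is constant on it, and the constant is $\bi$ because $T$ is asymptotic to $C$. Likewise, $(r,s)$ stays on one integral curve of the Lipschitz field $t$. The end is therefore contained in $M$, where $M$ is $C$ or a dilate of $M_\pm$. Both $T$ and $M$ are normal graphs over the end of $C$, so the cycle $T-M$ has compact support. By Lemma \ref{lem_vanish}, $T=M$. \qed

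\appendix
\section{Estimates for the coefficient functions}

This appendix proves Lemma \ref{lem_check}. We write $Q$ and $Q'$ for the first and second terms on the left of \eqref{c3}. The margins obtained below degenerate only as $w\to0$, which gives the asserted uniformity.

\subsection{The upper sector}
Here $t=(1-2w)\,\dd r+\sin2\alpha\,\dd s$. Also $4B=2r^2s^2-\frac14(1+f)r^4$, where $f=1-2w+\min(w,\frac1{12})$. By \eqref{upper}, \eqref{muy} and \eqref{m},
\[
(1-w)(\mu\,t+y\,n)=\frac{\dd(r^4f)}{4r^3}-w\,t~,\qquad m=2w(2-3w)~.
\]
In terms of $e=1-6w$, we have $m^2/w=(9-3e-5e^2-e^3)/6\leq3/2$.

For $w\leq\frac1{12}$ we have $1-k^2=2w-w^4/(4(1-w)^2)$. For $w\geq\frac1{12}$ we have $1-k\geq\frac{23}{22}w$ and $1+k\geq1.825$. In both cases $1-1.05w\leq k\leq1-w$, and
\begin{align}\label{Qup}
1-k^2\geq1.9w~,\qquad Q\leq0.79-0.263e-0.438e^2~.
\end{align}

\subsubsection{The range $0<w<1/12$} Here
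\[
\mu=1-3.5w+\frac{w^2(2-3w)}{1-w}~,\qquad y^2=\frac{4w(1-2w+1.5w^2)^2}{1-w}\leq4w(1-2w)~.
\]
Thus $1-3.5w\leq\mu\leq1-\frac{10}3w$, and $\lambda\geq\frac53w>m^2$. This gives \eqref{c1}.

Next, $0\leq k\mu-e\leq1.95w$ and $1-\mu^2-y^2\geq2.4w$. Since $1.95^2<1.9\cdot2.4$, we obtain \eqref{c2}.

Finally, $1-e^2-m^2\geq w(12-52w)>0$, so $Q'\leq4(1-2w)/(12-52w)\leq10/23$. As $e\geq1/2$, \eqref{Qup} gives $Q\leq0.55$. Hence \eqref{c3} holds.

\subsubsection{The range $1/12<w<1/6$} Put $v=1-3w+\frac1{12(1-w)}$, so that $0.59\leq v\leq1.1-3w$. Here
\[
\mu=(1-2w)v~,\qquad y^2=4w(1-w)v^2~,\qquad \mu^2+y^2=v^2~.
\]
Then $\lambda\geq2.6w-3w^2-0.05>1.5w$, which gives \eqref{c1}.

Next, $1-v\geq1.8w$, so $1-v^2\geq2.8w$. Moreover,
\[
-0.05w\leq k\mu-e\leq11w^2+\tfrac1{12}(1-2w)\leq2.2w~.
\]
Since $2.2^2<1.9\cdot2.8$, we obtain \eqref{c2}.

Finally, $0\leq e\leq\frac12$, $m^2\leq\frac14$, and $y^2\leq0.2(1-0.8e)(1+\frac56e)^2\leq0.2(1+0.87e)$. Therefore
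\[
Q'\leq\frac{y^2}{1-\frac43e^2}\leq0.2(1+0.87e)(1+2e^2)\leq0.2+0.261e+0.4e^2~.
\]
Together with \eqref{Qup}, this gives $Q+Q'\leq0.99$.

\subsection{The lower sector}
Let $I_1=(0,\frac12]$ and $I_2=[\frac12,\frac54)$. With $j$ as in \eqref{defj}, put
\begin{gather*}
J=(1+4u)j=\frac{5-4u}{E}~,\qquad c=\frac1{\sqrt{(1+u)(1+uj^2)}}~,\\
\ell=0.675-0.435u~,\qquad b=1.065u-0.3375~,\qquad \Pi=(1+4u)\ell-2kuJ~.
\end{gather*}
Then $\cos\beta=c(1-uj)$, $\sin\beta=c\sqrt u\,(1+j)$ and $r\dv t=c(E-3)$. So \eqref{muy} and \eqref{m} become
\begin{align}
2\lambda&=c\big(2k(1+4u)+\ell J\big)-(1+4u)~,\label{Al}\\
\sqrt u\,y&=|x|-c\,\Pi~,\label{Ay}\\
(1+4u)\,m/c&=2+2u+\tfrac12x(1+4u)E+bJ~.\label{Am}
\end{align}

Lemma \ref{lem_E} gives
\begin{align}\label{Jlow}
J\geq\frac{5+16u-16u^2}{5+12u}\geq1+0.3u-1.4u^2~.
\end{align}
The second inequality amounts to $2.5-12.6u+16.8u^2\geq0$. The same lemma gives
\begin{align}\label{Jup}\begin{split}
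&J\leq1.08~,\qquad j\leq\frac1{1+2.9u}\qquad\text{on }I_1~,\\
&J\leq(5-4u)(0.225+0.14u)<1~,\qquad j\leq\frac5{17}\qquad\text{on }I_2~,
\end{split}\end{align}
where we used the convexity of $1/(4-1.2u)$. In particular $j\leq1$, and
\[
\frac1{1+u}\leq c\leq\frac1{\sqrt{1+u}}\leq\frac1{1+0.4u}~.
\]

\subsubsection{Bounds on $y$} We claim that
\begin{align}\label{ybound}
|y|\leq\tfrac14\ \text{ on }I_1~,\qquad |y|\leq\tfrac16\ \text{ on }I_2~.
\end{align}
By \eqref{Jup},
\begin{align*}
\Pi-(1+u)|x|+\tfrac12u&\geq u(0.892-1.7392u)\geq0&&\text{on }I_1~,\\
\Pi-(1+u)|x|+\tfrac13u&\geq u(0.664-1.48u+0.871u^2)\geq0&&\text{on }I_2~.
\end{align*}
In particular $\Pi>0$. The upper bounds on $y$ follow from \eqref{Ay}, $c\geq1/(1+u)$ and $u/(1+u)\leq\sqrt u/2$.

For $u\leq\frac14$ we have $J\geq1$, and hence
\[
\Pi-(1+0.4u)|x|\leq0.905u-1.876u^2\leq\tfrac14\sqrt u~.
\]
This gives $y\geq-\frac14$ there.

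For all $u$, \eqref{Jlow} shows that $(5+12u)(0.8-\Pi)$ is at least
\[
(0.625-3.075u+4.32u^2)+u^3(3.12-3.84u)~.
\]
Both summands are positive on $(0,0.8]$. On $[0.8,1.25]$ the sum is concave and is positive at the endpoints. So $\Pi\leq0.8$, and
\[
-\sqrt u\,y\leq\frac{0.8}{\sqrt{1+u}}-|x|~.
\]
The right side is convex. At $u=\frac14,\frac12,\frac54$ it is less than $0.106,\ 0.109,\ 0.184$, and these numbers are less than $\frac14\sqrt u,\ \frac16\sqrt u,\ \frac16\sqrt u$ respectively. Since $\sqrt u$ is concave, \eqref{ybound} follows.

\subsubsection{Bounds on $m$} We claim that
\begin{align}\label{mbound}
-\tfrac18\leq m\leq\tfrac14u\ \text{ on }I_1~,\qquad 0\leq m\leq\tfrac1{10}(1+u)\ \text{ on }I_2~.
\end{align}
The upper bound on $E$ shows that \eqref{Am} is at least $0.3125-1.4u+1.56u^2+bJ$. This is positive on $I_2$.

On $I_1$ we have $0.8\leq J\leq1.08$, and $J\geq0.94$ where $b\leq0$. Hence $b-0.04\leq bJ\leq b+0.025$, and the two bounds on $E$ give
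\[
-0.065-0.335u\leq(1+4u)\,m/c\leq u(0.17125+1.365u)~.
\]
The left side is at least $-\frac18(1+4u)$. The right side is at most $\frac14u(1+4u)(1+0.4u)$, because $0.07875-0.265u+0.4u^2>0$. This proves \eqref{mbound} on $I_1$.

On $I_2$ we have $b>0$. By $E\geq4-1.2u$ and \eqref{Jup},
\begin{align*}
(1+4u)\,m/c&\leq0.2703125-1.209375u+3.52u^2-1.2204u^3\\
&\leq0.07(1+3u)(1+4u)-(u-1)^2(1.2204u-0.2392)~.
\end{align*}
So $m\leq0.07(1+3u)/\sqrt{1+u}$. The claim follows from $(1+3u)^2\leq2(1+u)^3$.

\subsubsection{Bounds on $\lambda$} We claim that
\begin{align}\label{lbound}
0.3\leq\lambda\leq0.7~,\qquad x^2\leq0.9\lambda~.
\end{align}
With $\sigma=\sqrt{1+u}\in[1,\frac32]$, let
\[
F=(1+4u)\Big(\frac{2k}\sigma-1\Big)=0.96\sigma^3-4\sigma^2+3.72\sigma+3-\frac{3.33}\sigma~.
\]
This function is concave in $\sigma$. Its tangent line at $\sigma=4/3$ shows that $F\leq0.64$. Its values at $u=\frac12$ and $u=\frac54$ show that $F\geq0.6$ on $I_2$. By \eqref{Al}, $2\lambda\leq F+\ell J<1.4$.

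On $I_2$ we have $uj^2\leq\frac19$, and $2kuj\leq\ell$ because $\Pi>0$. Therefore
\[
\frac{2k+\ell j}{\sqrt{1+uj^2}}\geq(2k+\ell j)\big(1-\tfrac12uj^2\big)\geq2k+\tfrac49\ell j~,
\]
and so $2\lambda\geq0.6+\frac8{27}\ell J$. For $u\geq0.6$, this proves \eqref{lbound} because $x^2\leq0.27$. For $0.5\leq u\leq0.6$ we have $\ell\geq0.41$ and $J\geq0.7$. There $\lambda\geq0.34$, while $x^2\leq0.3$.

On $I_1$ we show that $\lambda\geq0.51-0.35u$. This implies \eqref{lbound}, by the convexity of $x^2$ and a check at the endpoints. Since $1/c\leq1+\frac12u+\frac12uj^2$, it suffices to prove
\[
2k(1+4u)+\ell J\geq(2.02+3.3u)\big(1+\tfrac12u+\tfrac12uj^2\big)~.
\]
By \eqref{Jup}, $(1.01+1.65u)j^2\leq1.01/(1+4u)$. Using also \eqref{Jlow}, the difference of the two sides is at least
\[
\frac u{1+4u}\big(0.0875+2.6245u-6.453u^2+2.436u^3\big)~.
\]
The cubic is concave on $[0,\frac12]$ and is positive at both endpoints.

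\subsubsection{Conclusion}
Condition \eqref{c1} and $x^2+m^2<1$ follow from \eqref{mbound} and \eqref{lbound}.

For $e=0$, condition \eqref{c2} reads
\[
\frac{\mu^2}{1-k^2}+\frac{\lambda y^2}{\lambda-x^2}<1~.
\]
By \eqref{ybound} and \eqref{lbound}, the left side is at most $\frac{0.16}{0.459}+\frac{10}{16}<0.98$ on $I_1$, and at most $\frac{0.16}{0.319}+\frac{10}{36}<0.78$ on $I_2$.

It remains to check \eqref{c3}. In the ranges \eqref{mbound} we have $m>kx$, so $Q$ increases with $m$. On $I_1$, setting $m=u/4$ bounds the numerator of $Q$ by
\[
0.455625-0.1231875u+0.08285u^2-0.0156u^3\leq0.456-0.08u~.
\]
Consequently,
\[
Q+Q'\leq\frac{0.456-0.08u}{0.544-0.17u}+\frac1{16\,(1-\frac{64}{63}x^2)}~.
\]
The right side is convex in $u$, an upper bound for its value at $u=0$ is $0.955$, and one at $u=\frac12$ is $0.996$.

On $I_2$, setting $m=(1+u)/10$ gives
\[
Q\leq\frac{0.55675-0.258775u+0.05246u^2-0.00624u^3}{0.544375-0.162u-0.0144u^2}~.
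\]
The numerator is convex and the denominator is concave and positive. So the quotient is largest at an endpoint, and $Q\leq0.957$. Since $x^2\leq0.298$ and $m^2\leq0.051$, we also have $Q'\leq0.041$. This proves \eqref{c3}, and with it Lemma \ref{lem_check}.

\end{document}
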